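\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\thispagestyle{empty}

\centerline{\Large\bf A sharp Tutte polynomial inequality for regular graphs}

\bigskip\bigskip\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.}
Let $G$ be a $d$-regular graph on $n$ vertices, $d\ge3$, and let $T(G;x,y)$ be its Tutte polynomial. Bencs and Csikv\'ari conjectured that
$$T(G;2,1)^{1/n}\le \frac{(d-1)^{d-1}}{(d^2-2d-1)^{d/2-1}},$$
which says that graphs of large girth have asymptotically the most spanning forests. We prove this conjecture. More generally, we determine the largest exponential growth rate of $T(G;x,y)$ over $d$-regular graphs whenever $x,y\ge0$, $\max(x,y)\ge1$ and $(x-1)(y-1)\le1$. This gives the optimal rates for acyclic orientations, totally cyclic orientations, connected spanning subgraphs and the random-cluster model with $q\le 1$. The proof rests on an inequality between an arbitrary connected graph and its lifts, which we obtain from a polymer expansion with weights defined by depth-first search.

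\section{Introduction}

For a connected graph $G$, let $\tau(G)$ count its spanning trees, $\alpha(G)$ its acyclic orientations and $\alpha^*(G)$ its totally cyclic (that is, strongly connected) orientations. Let $F(G)$ count its spanning forests and $C(G)$ its connected spanning subgraphs. Two kinds of inequalities for these numbers have been studied.

The first kind compares them with one another. For graphs without loops and bridges, Merino and Welsh~\cite{MW} conjectured that $\max(\alpha,\alpha^*)\ge\tau$, and Conde and Merino~\cite{CM} that $\alpha\,\alpha^*\ge\tau^2$. The latter holds for series-parallel graphs~\cite{NR} and for sufficiently sparse or dense graphs~\cite{Vali}. Its matroid version was proved for lattice path matroids by Knauer, Mart\'inez-Sandoval and Ram\'irez Alfons\'in~\cite{KMR}, and is false in general~\cite{BCCP}. We do not settle the Merino--Welsh conjecture for graphs here, although we return to it at the end of the paper.

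The second kind asks how large each number can be when the degrees are given, and this is our subject. McKay~\cite{McKay} showed that among $d$-regular graphs the growth rate of $\tau$ is largest for graphs of large girth. The analogue for forests is the following conjecture, see~\cite{BC2,BCL}.

\begin{conj}[Bencs--Csikv\'ari]\label{conj:forest}
For $d\ge3$, every $d$-regular graph $G$ on $n$ vertices satisfies
\[
F(G)\le\left(\frac{(d-1)^{d-1}}{(d^2-2d-1)^{d/2-1}}\right)^{n}.
\]
\end{conj}

Since $\alpha(G)\le F(G)$, this would also bound the number of acyclic orientations. The constant is the growth rate of both numbers on graphs of large girth~\cite{BC1}, so it cannot be lowered. Kahale and Schulman~\cite{KS} obtained an upper bound $(d+\frac12+O(\frac1d))^n$, and Bencs and Csikv\'ari~\cite{BC2} improved it to $d^n$. Borb\'enyi, Csikv\'ari and Luo~\cite{BCL} used $2$-lifts to show that the optimal bound would follow from the conjecture that any two edges of a uniform random forest are negatively correlated (see~\cite{GW}).

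All five numbers are values of the Tutte polynomial:
\begin{gather*}
\tau(G)=T(G;1,1),\quad \alpha(G)=T(G;2,0),\quad \alpha^*(G)=T(G;0,2),\\
F(G)=T(G;2,1),\quad C(G)=T(G;1,2).
\end{gather*}
At each of these points $q:=(x-1)(y-1)$ is at most $1$, so it is natural to pose the problem for all $x,y\ge0$ with $q\le1$. To state the answer, fix $d\ge3$ and put $s=1-q$. If $y>1$, let $\rho$ be the largest number in $[0,1]$ such that
\begin{equation}\label{eq:rho}
(y-1)(\rho+\rho^2+\dots+\rho^{d-2})+s\rho^{d-1}\le1,
\end{equation}
and put
\[
\mu=\frac{y-s\rho^{d-1}}{y-1},\qquad \kappa=\frac{1-s\rho^{d}}{y-1}.
\]
Both are positive, because~\eqref{eq:rho} gives $s\rho^{d-1}<1$. If $0\le y\le1$, put
\[
(\mu,\kappa)=\begin{cases}\left(d-1,\ d-1-\frac{x}{d-1}\right)&\text{if }x\le d-1,\\ (x,\ x-1)&\text{if }x\ge d-1.\end{cases}
\]
In both cases let $\theta=\theta_d(x,y)=\mu^{d/2}\kappa^{1-d/2}$. Our main result is the following.

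\begin{thm}\label{thm:main}
Let $d\ge3$ and let $x,y\ge0$ satisfy $(x-1)(y-1)\le1$.
\begin{enumerate}
\item Every connected $d$-regular graph $G$ on $n$ vertices satisfies
\[
T(G;x,y)\le \kappa^{-1}\,\theta_d(x,y)^n .
\]
\item Suppose that $\max(x,y)\ge1$. Let $G_1,G_2,\dots$ be connected $d$-regular graphs, bridgeless if $x=0$, whose girth tends to infinity. Then
\[
T(G_j;x,y)^{1/|V(G_j)|}\longrightarrow\theta_d(x,y).
\]
\end{enumerate}
\end{thm}

The point $(2,1)$ gives Conjecture~\ref{conj:forest}. The resulting bounds for $\alpha$, $\alpha^*$ and $C$ are listed in Corollary~\ref{cor:counts}. For $x\ge1$ and $0\le y\le1$, part (2) is due to Bencs and Csikv\'ari~\cite{BC1}, and for $y<1$ we simply quote their theorem. At $(1,1)$, McKay's upper bound is better than ours by a polynomial factor.

The main step is an inequality that needs no assumption on the degrees. Lifts are defined in Section~\ref{sec:basic}.

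\begin{thm}\label{thm:lift}
Let $x\ge0$, $y\ge1$ and $(x-1)(y-1)\le1$. Let $G$ be a connected graph with a vertex $r$, and let $\widehat G$ be obtained from a $k$-lift of $G$ by identifying the $k$ vertices above $r$. Then
\[
T(\widehat G;x,y)\ge T(G;x,y)^k .
\]
\end{thm}

Ruozzi~\cite{Ruozzi} proved that for $q\ge1$ the random-cluster partition function of a $k$-lift is at most the $k$-th power of that of the base graph. Theorem~\ref{thm:lift} shows that the inequality is reversed for $0<q\le1$ (Corollary~\ref{cor:RC}). Our method also extends the bounded-degree case of Lyons' theorem on spanning trees~\cite{Lyons} to forests, connected subgraphs and the region between them.

\begin{thm}\label{thm:local}
Let $x,y\ge1$ and $(x-1)(y-1)\le1$. Let $G_1,G_2,\dots$ be connected graphs of bounded degree, with $|V(G_j)|\to\infty$, that converge in the Benjamini--Schramm sense. Then $|V(G_j)|^{-1}\log T(G_j;x,y)$ converges.
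\end{thm}

Two ideas come from earlier work. Comparing a graph with its lifts by deletion, contraction and a correlation inequality is the approach of~\cite{BCL}. We modify it by identifying one fibre, after which only edges at a common vertex have to be compared. Our polymer expansion is modelled on the cluster-popping method of Gorodezky and Pak~\cite{GP} and Guo and Jerrum~\cite{GJ}, which corresponds to the line $x=1$. For other correlation bounds for forests, see Huang~\cite{Huang} and Leake and Li~\cite{LL}.

Section~\ref{sec:basic} fixes notation and contains three elementary lemmas. In Section~\ref{sec:wiring} we introduce the wiring polynomial of a graph and determine the signs of the coefficients of its logarithm. We prove Theorem~\ref{thm:lift} in Section~\ref{sec:lifts}, and Theorems~\ref{thm:main} and~\ref{thm:local} in Section~\ref{sec:regular}.

\section{Basic definitions and properties}\label{sec:basic}

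Graphs are finite unless stated otherwise. They may have loops and parallel edges, and a loop adds $2$ to the degree. For $G=(V,E)$ and $A\subseteq E$, let $c(A)$ be the number of components of $(V,A)$. The \emph{Tutte polynomial} is
\[
T(G;x,y)=\sum_{A\subseteq E}(x-1)^{c(A)-c(E)}(y-1)^{c(A)+|A|-|V|}.
\]
We write $T(G)$ when the point $(x,y)$ is fixed, and we use the convention $0^0=1$. Recall that
\[
T(G)=\begin{cases}y\,T(G\setminus e)&\text{if $e$ is a loop,}\\ x\,T(G/e)&\text{if $e$ is a bridge,}\\ T(G\setminus e)+T(G/e)&\text{otherwise.}\end{cases}
\]
Hence $T$ has non-negative coefficients, degree at most $|V|$ in $x$ and degree at most $|E|$ in $y$. If $y>0$, then $T(G)>0$ for $x>0$, and also for $x=0$ when $G$ is bridgeless.

For disjoint $S,S'\subseteq V$, let $e(S,S')$ be the number of edges between them. We write $\Gamma\vdash S$ if $\Gamma$ is a partition of $S$ into non-empty blocks, and $e(\Gamma)$ for the number of edges joining different blocks. A \emph{root set} is a set $U\subseteq V$ that meets every component of $G$. The connected graph $G_U$ arises by identifying the vertices of $U$ and keeping all edges.

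To construct a \emph{$k$-lift} of $G$, orient the edges arbitrarily and choose a permutation $\pi_e$ of $[k]=\{1,\dots,k\}$ for each edge $e$. The lift has vertex set $V\times[k]$, and an edge $e$ from $i$ to $j$ gives the $k$ edges joining $(i,h)$ to $(j,\pi_e(h))$. The set $\{i\}\times[k]$ is the \emph{fibre} over $i$. Lifting preserves degrees. If $G$ is connected, then every fibre is a root set. If $G$ is bridgeless, then so is the lift, because the preimage of a cycle is a union of cycles.

\begin{lem}\label{lem:girth}
Every graph has lifts of arbitrarily large girth.
\end{lem}

\begin{proof}
Fix $g$. Free groups are residually finite, so there is a finite group with elements $h_e$, $e\in E$, in which no non-empty reduced word of length at most $g$ in the letters $h_e^{\pm1}$ is trivial. Let $\pi_e$ be right multiplication by $h_e$. A cycle in the lift spells a reduced word that is trivial in the group, so its length exceeds $g$.
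\end{proof}

\begin{lem}\label{lem:contract}
Let $x\ge0$, $y\ge1$ and $q\le1$. If $H$ is connected and $e$ is not a loop, then $T(H)\ge x\,T(H/e)$.
\end{lem}

\begin{proof}
Equality holds for a bridge. Otherwise we need $T(H\setminus e)\ge(x-1)T(H/e)$, which is clear for $x\le1$. For $x>1$, compare the terms of a set $A\subseteq E(H)\setminus\{e\}$ on the two sides. They are equal if $A$ does not connect the ends of $e$. If it does, the term on the right is $q$ times the non-negative term on the left.
\end{proof}

\begin{lem}\label{lem:submod}
Let $f$ be a positive function on the subsets of $[k]$ such that
\[
f(S\cup\{i\})\,f(S\cup\{j\})\ge f(S)\,f(S\cup\{i,j\})
\]
for all $S$ and all distinct $i,j\notin S$. Then $\sum_S f(S)\ge\bigl(f(\emptyset)^{1/k}+f([k])^{1/k}\bigr)^k$.
\end{lem}

\begin{proof}
Let $g_h$ be the average of $\log f(S)$ over the sets of size $h$. Averaging the hypothesis gives $2g_{h+1}\ge g_h+g_{h+2}$, and so $g_h\ge(1-\frac hk)g_0+\frac hk g_k$. By the inequality of arithmetic and geometric means,
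\[
\sum_{|S|=h}f(S)\ge\binom kh f(\emptyset)^{1-h/k}f([k])^{h/k}.
\]
Now sum over $h$.
\end{proof}

\section{The wiring polynomial and closed branches}\label{sec:wiring}

In this section we fix $x\ge0$ and $y>1$ with $q\le1$, and we put
\[
s=1-q,\qquad u=1/y,\qquad p=1-u .
\]
The assumptions on $x$ amount to $0\le s\le y$. Note that $q$ may be negative.

Keep each edge of $G$ independently with probability $p$, and call the vertex sets of the resulting components \emph{clusters}. Take a variable $z_i$ for each vertex and write $z^S=\prod_{i\in S}z_i$. The \emph{wiring polynomial} of $G$ is
\[
P_G(z)=\Ex\prod_{C\text{ cluster}}\bigl(1-s\,z^C\bigr).
\]
It has degree at most one in each variable, and its constant term is $1$. For $U\subseteq V$, let $P_G[U]$ be its value when $z_i=0$ on $U$ and $z_i=1$ elsewhere. Then $P_G[U]$ is the expectation of $q$ raised to the number of clusters that avoid $U$. Comparing with the definition of $T$ gives the following.

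\begin{obs}\label{obs:tutte}
If $U$ is a root set, then $P_G[U]=y^{-|E|}(y-1)^{|V|-|U|}\,T(G_U)$.
\end{obs}

Our aim is to show that $-\log P_G$ has non-negative Taylor coefficients. Consider the same random subgraph inside the induced graph $G[S]$. Let $R(S)$ be the probability that it is connected, and let $M(S)$ be the expectation of $(-s)^{\text{number of components}}$, with $M(\emptyset)=1$. Expanding the product in $P_G$, and calling $S$ the union of the chosen clusters, we get
\begin{equation}\label{eq:PM}
P_G(z)=\sum_{S\subseteq V}z^S\,u^{e(S,V\setminus S)}M(S).
\end{equation}
Conditioning on the component of a vertex $i\in S$ gives
\begin{equation}\label{eq:MR}
M(S)=-s\sum_{i\in L\subseteq S}R(L)\,u^{e(L,S\setminus L)}M(S\setminus L).
\end{equation}
Define numbers $a(C)$, for non-empty $C\subseteq V$, recursively by
\begin{equation}\label{eq:defa}
M(S)=\sum_{\Gamma\vdash S}u^{2e(\Gamma)}\prod_{C\in\Gamma}\bigl(-a(C)\bigr).
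\end{equation}
The factor $2$ in the exponent lets each block account for its own boundary. Indeed, \eqref{eq:PM} becomes
\begin{equation}\label{eq:polymer}
P_G(z)=\sum_{\Gamma}\ \prod_{C\in\Gamma}\bigl(-a(C)\,u^{e(C,V\setminus C)}z^C\bigr),
\end{equation}
where $\Gamma$ runs over all families of pairwise disjoint non-empty subsets of $V$. So $P_G$ is the partition function of a gas of polymers whose only interaction is that they may not overlap.

To find the sign of $a(C)$ we use a random digraph $D$. Replace each non-loop edge by two opposite arcs, and keep each arc independently with probability $p$. We need the known fact (see~\cite{McD}) that a vertex $i\in L$ reaches all of $L$ in $D[L]$ with probability $R(L)$. To check it, note that both probabilities, as functions $f$ of $L$, satisfy
\[
\sum_{i\in L\subseteq S}f(L)\,u^{e(L,S\setminus L)}=1\qquad\text{for all }S\ni i,
\]
and that these equations determine $f$.

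Fix a linear order of the arcs. For $i\in K\subseteq V$, run depth-first search in $D[K]$ from $i$, examining the arcs out of each vertex in this order. Suppose that the search visits all of $K$. A \emph{branch} is a set consisting of a vertex $w\ne i$ and all its descendants in the search tree. A branch is \emph{closed} if no arc of $D[K]$ leaves it. Put
\[
X_i(K)=\begin{cases}q^{\text{number of closed branches}}&\text{if the search visits all of }K,\\0&\text{otherwise.}\end{cases}
\]

\begin{prop}\label{prop:positive}
For all $i\in K\subseteq V$ we have $a(K)=s\,\Ex X_i(K)\ge0$.
\end{prop}

\begin{proof}
We first show that $\Ex X_i(K)\ge0$. Call the arc opposite to an arc of the search tree a \emph{return arc}. Its head has already been visited when it is examined, so adding or removing it does not affect the search. Condition on a spanning search tree and on the states of all arcs other than its return arcs. The return arcs are then still independent, each present with probability $p$. The return arc out of $w$ leaves the branch of $w$ and no other branch. So if $j$ branches are left by no other arc, the conditional expectation of $X_i(K)$ is
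\[
(p+uq)^j=(1-s/y)^j\ge0 .
\]

We prove the identity by induction. Fix $i\in S$, and assume the identity for all sets smaller than $S$ and all starting vertices.

Let $i\in K\subseteq S$. Write $q=1-s$ and expand $X_i(K)$ as a sum, over sets of closed branches, of powers of $-s$. Any two branches are nested or disjoint. Grouping the terms according to the family $\Gamma$ of maximal chosen branches, we get, when the search visits all of $K$,
\[
X_i(K)=\sum_{\Gamma}\ \prod_{C\in\Gamma}(-s)\,q^{\text{number of closed branches properly contained in }C}.
\]
Here $\Gamma$ runs over the families of pairwise disjoint closed branches.

Now fix a family $\Gamma$ of disjoint non-empty subsets of $K\setminus\{i\}$, and put $L=K\setminus\bigcup\Gamma$. The search visits all of $K$ and every member of $\Gamma$ is a closed branch if and only if the following hold:
\begin{itemize}
\item[(a)] no arc of $D[K]$ leaves any $C\in\Gamma$;
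\item[(b)] $i$ reaches all of $L$ in $D[L]$;
\item[(c)] every $C\in\Gamma$ receives an arc from $L$;
\item[(d)] for every $C\in\Gamma$, the first visited vertex $w_C$ of $C$ reaches all of $C$ in $D[C]$.
\end{itemize}
Under (a), a search that enters $C$ stays inside $C$ until it backtracks to the vertex of $L$ from which it came. This has two consequences. First, the vertices $w_C$ are determined by the arcs with tail in $L$. Second, under (d) the closed branches properly contained in $C$ are those of the search in $D[C]$ from $w_C$. So the term of $\Gamma$ is the indicator of (a), (b) and (c), multiplied by $\prod_{C\in\Gamma}(-s)X_{w_C}(C)$.

The events (a), (b), (c) and the digraphs $D[C]$ depend on disjoint sets of arcs. By induction, $s\,\Ex X_w(C)=a(C)$ for every $w\in C$. Therefore
\begin{equation}\label{eq:Xrec}
\Ex X_i(K)=\sum_{i\in L\subseteq K}R(L)\sum_{\Gamma\vdash K\setminus L}u^{2e(\Gamma)}\prod_{C\in\Gamma}\bigl(-a(C)\bigr)u^{e(L,C)}\bigl(1-u^{e(L,C)}\bigr).
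\end{equation}

Consider the sum
\[
\Sigma=\sum_{i\in K\subseteq S}\Ex X_i(K)\;u^{2e(K,S\setminus K)}M(S\setminus K).
\]
Insert~\eqref{eq:Xrec}, and expand $M(S\setminus K)$ by~\eqref{eq:defa} over partitions $\Gamma'\vdash S\setminus K$. Then $\Lambda=\Gamma\cup\Gamma'$ is a partition of $S\setminus L$, and
\[
u^{2e(\Gamma)}\,u^{2e(\Gamma')}\,u^{2e(K,S\setminus K)}=u^{2e(\Lambda)}\prod_{C\in\Gamma'}u^{2e(L,C)}.
\]
Given $L$ and $\Lambda$, each block $C$ may be assigned freely to $\Gamma$ or to $\Gamma'$. Apart from $-a(C)$, the two choices together contribute
\[
u^{e(L,C)}\bigl(1-u^{e(L,C)}\bigr)+u^{2e(L,C)}=u^{e(L,C)} .
\]
Using~\eqref{eq:defa} again, we find $\Sigma=\sum_{L}R(L)\,u^{e(L,S\setminus L)}M(S\setminus L)$. Hence $-s\Sigma=M(S)$ by~\eqref{eq:MR}.

On the other hand, singling out the block of $i$ in~\eqref{eq:defa} gives
\[
M(S)=-\sum_{i\in K\subseteq S}a(K)\,u^{2e(K,S\setminus K)}M(S\setminus K).
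\]
The terms with $K\ne S$ in these two expressions for $M(S)$ agree by induction. So the terms with $K=S$ agree as well.
\end{proof}

Write, as a formal power series,
\[
-\log P_G(z)=\sum_m c_m z^m ,
\]
where $m=(m_i)_{i\in V}$ runs over the non-zero vectors of non-negative integers. Let $|m|=\sum_i m_i$, and let $\supp m$ be the set of $i$ with $m_i\ge1$. Passing from~\eqref{eq:polymer} to the signs of the $c_m$ is standard for hard-core gases, see Scott and Sokal~\cite{SS}. We include the short argument.

\begin{prop}\label{prop:series}
The coefficients $c_m$ have the following properties.
\begin{enumerate}
\item $c_m\ge0$ for all $m$.
\item $c_m$ depends only on $m$, the graph $G[\supp m]$ and the degrees of its vertices in $G$. It is zero if $G[\supp m]$ is disconnected.
\item Let $U$ be a root set, and suppose that $x>0$ or that $G_U$ is bridgeless. If $z\in[0,1]^V$ vanishes on $U$, then $P_G(z)>0$ and the series converges to $-\log P_G(z)$.
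\end{enumerate}
\end{prop}

\begin{proof}
Let $P_S$ be obtained from $P_G$ by setting the variables outside $S$ to zero. By~\eqref{eq:polymer}, for $i\in S$ we have $P_S/P_{S\setminus\{i\}}=1-h$, where
\[
h=\sum_{i\in C\subseteq S}a(C)\,u^{e(C,V\setminus C)}z^C\,\frac{P_{S\setminus C}}{P_{S\setminus\{i\}}}.
\]
We claim that $h$, and hence $P_{S\setminus\{i\}}/P_S=1/(1-h)$, has non-negative coefficients. Each quotient in $h$ is a product of quotients $P_{S'\setminus\{j\}}/P_{S'}$ with $|S'|<|S|$. So the claim follows from Proposition~\ref{prop:positive} by induction on $|S|$. Adding the vertices one at a time writes $-\log P_G$ as a sum of series $-\log(1-h)$, which proves (1).

The number $c_m$ is also a coefficient of $-\log P_S$ for $S=\supp m$. By~\eqref{eq:PM}, $P_S$ is determined by $G[S]$ and the degrees, and it is a product over the components of $G[S]$. This proves (2).

For (3), the points in question form a box. The values of $P_G$ at its corners are the numbers $P_G[U']$ with $U'\supseteq U$, which are positive by Observation~\ref{obs:tutte}. As $P_G$ has degree at most one in each variable, it is positive on the whole box. So $t\mapsto-\log P_G(tz)$ is analytic near $[0,1]$, and its Taylor coefficients at $0$ are non-negative. By Pringsheim's theorem, a finite radius of convergence of such a series is a singular point. Hence the radius exceeds $1$.
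\end{proof}

\begin{cor}\label{cor:submod}
Let $U$ be as in Proposition~\ref{prop:series}(3), and let $i,j\notin U$ be distinct vertices. Then $P_G[U]\le P_G[U\cup\{i\}]$ and
\[
T(G_{U\cup\{i\}})\,T(G_{U\cup\{j\}})\ge T(G_U)\,T(G_{U\cup\{i,j\}}).
\]
\end{cor}

\begin{proof}
For $U'\supseteq U$, the number $-\log P_G[U']$ is the sum of the $c_m$ whose support avoids $U'$. This gives the first inequality. By Observation~\ref{obs:tutte}, the logarithm of the ratio of the two sides of the second inequality is the sum of the $c_m$ whose support avoids $U$ and contains both $i$ and $j$.
\end{proof}

\section{The inequality for lifts}\label{sec:lifts}

Corollary~\ref{cor:submod} is a negative correlation inequality for two edges at the identified vertex. It says nothing about disjoint edges. In $\widehat G$, however, all lifts of an edge at $r$ share a vertex, and deleting or contracting all of them produces a graph of the same kind.

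\begin{proof}[Proof of Theorem~\ref{thm:lift}]
By continuity we may assume that $x>0$ and $y>1$. We use induction on the number of edges of $G$. If there are none, both sides equal $1$. Otherwise let $e$ be an edge at $r$, and let $e_1,\dots,e_k$ be its lifts. Keeping the permutations of the other edges, we obtain lifts of $G\setminus e$ and $G/e$. We write $\widehat{G\setminus e}$ and $\widehat{G/e}$ for the results of identifying the fibre over $r$ in these lifts.

If $e$ is a loop, then $e_1,\dots,e_k$ are loops of $\widehat G$. By induction,
\[
T(\widehat G)=y^k\,T(\widehat{G\setminus e})\ge\bigl(y\,T(G\setminus e)\bigr)^k=T(G)^k .
\]

Now let $e$ join $r$ to $b\ne r$. In $\widehat G$, the edge $e_h$ joins the identified vertex to a vertex $b_h$, where $b_1,\dots,b_k$ are the $k$ distinct vertices above $b$. Contracting $e_1,\dots,e_k$ gives $\widehat{G/e}$, and none of these edges becomes a loop along the way. If $e$ is a bridge, then $k$ applications of Lemma~\ref{lem:contract} and the induction hypothesis give
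\[
T(\widehat G)\ge x^k\,T(\widehat{G/e})\ge\bigl(x\,T(G/e)\bigr)^k=T(G)^k .
\]

Finally, suppose that $e$ is not a bridge. Let $H$ be the lift of the connected graph $G\setminus e$, and let $U$ be the fibre over $r$, which is a root set of $H$. For $S\subseteq[k]$ put
\[
f(S)=T\bigl(H_{U\cup\{b_h:\,h\in S\}}\bigr).
\]
This is the value of $T$ on the minor of $\widehat G$ in which $e_h$ is contracted for $h\in S$ and deleted for $h\notin S$. Since $H_U$ is connected, no $e_h$ becomes a bridge while these minors are formed. Therefore $T(\widehat G)=\sum_S f(S)$. By Corollary~\ref{cor:submod}, Lemma~\ref{lem:submod} applies to $f$. Together with the induction hypothesis it gives
\[
T(\widehat G)^{1/k}\ge T(\widehat{G\setminus e})^{1/k}+T(\widehat{G/e})^{1/k}\ge T(G\setminus e)+T(G/e)=T(G).\qedhere
\]
\end{proof}

For forests and for the random-cluster model, the identification of the fibre can be dropped. Let $Z(G;q,v)=\sum_{A\subseteq E}q^{c(A)}v^{|A|}$.

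\begin{cor}\label{cor:RC}
Let $H$ be a $k$-lift of a graph $G$. Then $F(H)\ge F(G)^k$, and
\[
Z(H;q,v)\ge Z(G;q,v)^k\qquad\text{for all }0<q\le1\text{ and }v>0.
\]
\end{cor}

\begin{proof}
Both quantities are multiplicative over components, so we may assume that $G$ is connected, with $n$ vertices. Form $\widehat G$ from $H$. Every forest of $\widehat G$ is a forest of $H$, which gives the first claim.

For the second, put $x=1+q/v$ and $y=1+v$, so that $Z(G;q,v)=q\,v^{n-1}T(G)$. Identifying $k$ vertices lowers $c(A)$ by at most $k-1$. Since $q\le1$, it follows that
\[
Z(H;q,v)\ge q^{k-1}Z(\widehat G;q,v)=q^kv^{k(n-1)}T(\widehat G)\ge Z(G;q,v)^k.\qedhere
\]
\end{proof}

\section{The sharp bound for regular graphs}\label{sec:regular}

The proof of Theorem~\ref{thm:main} has three steps.
\begin{itemize}
\item We sum the series of Proposition~\ref{prop:series} on the infinite $d$-regular tree.
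\item We pass to a lift of large girth and truncate its series. As all terms have the same sign, this gives the upper bound.
\item We estimate the tail of the series, which gives the matching lower bound for graphs of large girth.
\end{itemize}
Until the proof of the theorem itself, we keep the assumptions and the notation of Section~\ref{sec:wiring}. In particular $y>1$.

Let $o$ be a vertex of the infinite $d$-regular tree. By Proposition~\ref{prop:series}(2), the coefficient $c_m$ is defined for every finitely supported vector $m$ on this tree, and the sums
\[
\gamma_j=\sum_{|m|=j,\ m_o\ge1}c_m,\qquad \beta_j=\sum_{|m|=j}m_o\,c_m
\]
have finitely many non-zero terms. By the same proposition, if $H$ is a $d$-regular graph of girth greater than $2j$ and $i$ is any of its vertices, then the coefficients of $H$ satisfy
\begin{equation}\label{eq:localtree}
\sum_{|m|=j,\ m_i\ge1}c_m=\gamma_j,\qquad \sum_{|m|=j}c_m=|V(H)|\,\frac{\beta_j}{j}.
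\end{equation}

\begin{prop}\label{prop:tree}
We have
\[
\sum_{j\ge1}\gamma_j=-\log(1-s\rho^d),\qquad I:=\sum_{j\ge1}\frac{\beta_j}{j}=\frac d2\log y-\log\bigl((y-1)\theta\bigr).
\]
\end{prop}

\begin{proof}
If $s=0$, then all $c_m$ vanish and $(y-1)\theta=y^{d/2}$. So assume $s>0$.

Take the ball of radius $\ell+1$ around $o$. Set $z_i=0$ on its leaves and $z_i=t\in[0,1]$ on its other vertices, except that $z_o$ remains a variable. Identifying the leaves gives a bridgeless graph, so Proposition~\ref{prop:series}(3) applies.

For a vertex $w$, consider the clusters in the subtree formed by $w$ and its descendants. Let $C_w$ be the cluster of $w$, and put
\[
A_w=\Ex\prod_{C\ne C_w}(1-sz^C),\qquad B_w=\Ex\Bigl[z^{C_w}\prod_{C\ne C_w}(1-sz^C)\Bigr].
\]
A leaf has $A_w=1$ and $B_w=0$. Conditioning on the edges from $w$ to its children $w'$ gives
\[
A_w=\prod_{w'}\bigl(A_{w'}-suB_{w'}\bigr),\qquad B_w=z_w\prod_{w'}\bigl(pB_{w'}+u(A_{w'}-sB_{w'})\bigr).
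\]
Thus
\[
\frac{B_w}{A_w}=z_w\prod_{w'}\varphi\Bigl(\frac{B_{w'}}{A_{w'}}\Bigr),\qquad\text{where }\ \varphi(\xi)=\frac{1+(y-1-s)\xi}{y-s\xi}.
\]
If $s<y$, then $\varphi$ is an increasing bijection from $[0,1]$ to $[1/y,1]$. If $s=y$, then $\varphi$ equals $1/y$ on $[0,1)$. Define $\rho_0=1/y$ and $\rho_{h+1}=\varphi(t\rho_h^{d-1})$. In either case $\rho_h$ is non-decreasing in $h$ and in $t$, and it converges to the least solution $\rho(t)\in[1/y,1]$ of
\begin{equation}\label{eq:fixed}
y\,\rho(t)-1=t\,\rho(t)^{d-1}\bigl(y-1-s+s\rho(t)\bigr).
\end{equation}
Let $\psi(\rho)$ denote the left side of~\eqref{eq:rho}. For $t=1$, equation~\eqref{eq:fixed} factors as
\[
\bigl(1-\rho(1)\bigr)\bigl(\psi(\rho(1))-1\bigr)=0 .
\]
The function $\psi$ is increasing, and $\psi(1/y)\le1$ because $s\le y$. Hence $\rho(1)=\rho$.

The wiring polynomial of the ball is $A_o-sB_o=A_o(1-sz_o\rho_\ell^d)$, and $A_o$ does not involve $z_o$. So the terms of the series that contain $z_o$ add up to $-\log(1-sz_o\rho_\ell^d)$. Evaluate this function, and its image under $z_o\,\partial/\partial z_o$, at $z_o=t$. Letting $\ell\to\infty$, we get by monotone convergence
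\begin{equation}\label{eq:genfun}
\sum_j\gamma_jt^j=-\log\bigl(1-st\rho(t)^d\bigr),\qquad \sum_j\beta_jt^j=\frac{st\rho(t)^d}{1-st\rho(t)^d}.
\end{equation}
Both sums are finite on $[0,1]$, since $s\rho^d<1$. Setting $t=1$ proves the first formula.

By~\eqref{eq:genfun}, the function $\eta=\rho(t)$ is continuous on $(0,1]$ and differentiable on $(0,1)$. Put $\xi=t\eta^{d-1}$ and
\[
\Phi(t)=\frac d2\log(y-s\xi)-\Bigl(\frac d2-1\Bigr)\log(1-s\xi\eta).
\]
Equation~\eqref{eq:fixed} reads $y\eta-1=\xi(y-1-s+s\eta)$. Differentiating it gives $\eta'(y-s\xi)=\xi'(y-1-s+s\eta)$. These two relations imply
\[
\xi'\,\frac{1-s\xi\eta}{y-s\xi}=\xi'\eta-\xi'\,\frac{y\eta-1}{y-s\xi}=\xi'\eta-\xi\eta' .
\]
Consequently
\begin{align*}
(1-s\xi\eta)\,\Phi'(t)&=-\frac d2\,s\,(\xi'\eta-\xi\eta')+\Bigl(\frac d2-1\Bigr)s\,(\xi'\eta+\xi\eta')\\
&=-s\bigl(\xi'\eta-(d-1)\xi\eta'\bigr)=-s\eta^d .
\end{align*}
By~\eqref{eq:genfun}, this says that $\Phi'(t)=-\sum_j\beta_jt^{j-1}$. Finally, $\Phi(t)\to\frac d2\log y$ as $t\to0$, and $\Phi(1)=\log((y-1)\theta)$. Integrating over $(0,1)$ proves the second formula.
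\end{proof}

For the lower bound we move slightly inside the region of convergence. Let $G$ be a connected graph with $n$ vertices and a vertex $r$. For $t\in[0,1]$, let $Q(t)$ be the value of $P_G$ when $z_r=0$ and all other variables equal $t$. Since $P_G$ has degree at most one in each variable,
\begin{equation}\label{eq:Q}
Q(t)=\Ex\,P_G[W\cup\{r\}],
\end{equation}
where $W$ contains each vertex other than $r$ independently with probability $1-t$. In particular $Q(1)=P_G[\{r\}]$. Put $\lambda=y/((y-1)\min(1,x))$ if $x>0$, and $\lambda=y/(y-1)$ if $x=0$. Note that $\lambda>1$.

\begin{lem}\label{lem:tail}
Let $G$ be connected, and bridgeless if $x=0$.
\begin{enumerate}
\item If $i\notin U$ has a neighbour in $U$, then $P_G[U\cup\{i\}]\le\lambda\,P_G[U]$.
\item For all $t\in[0,1]$ and $J\ge1$,
\[
0\le-\log Q(t)-\sum_{|m|\le J,\ m_r=0}c_mt^{|m|}\le t^J\,n\log\lambda .
\]
\end{enumerate}
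\end{lem}

\begin{proof}
Let $e$ join $i$ to $U$. The graph $G_{U\cup\{i\}}$ is $G_U/e$ with one extra loop. By Observation~\ref{obs:tutte},
\[
\frac{P_G[U\cup\{i\}]}{P_G[U]}=\frac{y}{y-1}\cdot\frac{T(G_U/e)}{T(G_U)}.
\]
The last quotient equals $1/x$ if $e$ is a bridge of $G_U$, and is at most $1$ otherwise. This proves (1).

Applying (1) repeatedly gives $1=P_G[V]\le\lambda^{n}Q(1)$. Hence $\sum_{m_r=0}c_m\le n\log\lambda$, and (2) follows from Proposition~\ref{prop:series}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $y>1$. If $x=0$, we may assume that $G$ is bridgeless, since otherwise $T(G)=0$.

For (1), fix $J$. By Lemma~\ref{lem:girth}, there is a $k$-lift $H$ of $G$ with girth greater than $2J$. Let $U$ be a fibre. The number $-\log P_H[U]$ is the sum of the $c_m$ whose support avoids $U$. Keep only the terms with $|m|\le J$. By~\eqref{eq:localtree} and the non-negativity of the $c_m$,
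\[
-\log P_H[U]\ge\sum_{|m|\le J}c_m-\sum_{i\in U}\ \sum_{|m|\le J,\ m_i\ge1}c_m=kn\sum_{j\le J}\frac{\beta_j}{j}-k\sum_{j\le J}\gamma_j .
\]
Theorem~\ref{thm:lift} and Observation~\ref{obs:tutte} now give
\[
\log T(G)\le\frac1k\log T(H_U)\le\frac{dn}{2}\log y-(n-1)\log(y-1)-n\sum_{j\le J}\frac{\beta_j}{j}+\sum_{j\le J}\gamma_j .
\]
By Proposition~\ref{prop:tree}, the right side tends to $n\log\theta-\log\kappa$ as $J\to\infty$. This proves (1) for $y>1$.

For (2), only a lower bound remains to be shown. Fix $\ell$, $J$ and $t<1$. Let $G$ be a member of the sequence with $n$ vertices and girth greater than $2\max(\ell,J)$. Choose a maximal set $N$ of vertices at pairwise distance greater than $2\ell$. The balls of radius $\ell$ around them are disjoint and have at least $2^\ell$ vertices each, so $|N|\le2^{-\ell}n$. Every vertex is within distance $2\ell$ of $N$. Since $G$ is connected, joining the points of $N$ at distance at most $4\ell+1$ yields a connected graph on $N$. So there is a set $U_0\supseteq N$ that induces a connected subgraph of $G$ and has size at most $(4\ell+1)2^{-\ell}n$.

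Choose $r\in U_0$. For any $W\subseteq V$, the set $W\cup U_0$ lies in a connected set of at most $|U_0|+2\ell|W|$ vertices. By Corollary~\ref{cor:submod} and Lemma~\ref{lem:tail}(1),
\[
P_G[W\cup\{r\}]\le\lambda^{|U_0|+2\ell|W|}\,Q(1).
\]
Taking expectations in~\eqref{eq:Q}, we get
\[
Q(t)\le\lambda^{|U_0|}\bigl(t+(1-t)\lambda^{2\ell}\bigr)^n\,Q(1).
\]
On the other hand, Lemma~\ref{lem:tail}(2) and~\eqref{eq:localtree} give $-\log Q(t)\le nI+t^Jn\log\lambda$. Therefore
\[
\frac1n\log Q(1)\ge-I-\bigl(t^J+(4\ell+1)2^{-\ell}\bigr)\log\lambda-\log\bigl(t+(1-t)\lambda^{2\ell}\bigr).
\]
Take the lower limit along the sequence. Then let $J\to\infty$, next $t\to1$, and finally $\ell\to\infty$. The right side tends to $-I$. By Observation~\ref{obs:tutte} and Proposition~\ref{prop:tree}, this means that $\liminf T(G_j)^{1/|V(G_j)|}\ge\theta$.

We turn to $y\le1$, and first check that $\mu$ and $\kappa$ are continuous as $y\downarrow1$ with $x$ fixed. We have $\rho=1$ exactly when $x\ge d-1$, and then $(\mu,\kappa)=(x,x-1)$. If $x<d-1$, then equality holds in~\eqref{eq:rho}, that is,
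\[
\frac{1-\rho^{d-1}}{y-1}=\rho+\dots+\rho^{d-2}-(x-1)\rho^{d-1}.
\]
As $1/y\le\rho\le1$, it follows that $(1-\rho)/(y-1)\to(d-1-x)/(d-1)$. Hence
\begin{align*}
\mu&=1+\rho+\dots+\rho^{d-2}\longrightarrow d-1,\\
\kappa&=\frac{1-\rho}{y-1}+\rho(\mu-1)\longrightarrow d-1-\frac{x}{d-1}.
\end{align*}

So (1) holds for $y=1$ by continuity. It holds for $y<1$ because $T(G;x,y)\le T(G;x,1)$. Part (2) for $y=1$ follows from (1) and the inequality $T(G;x,1)\ge y^{-dn/2}\,T(G;x,y)$, by letting $y\downarrow1$. The remaining case of (2) is $x\ge1$ and $0\le y<1$. This is the theorem of Bencs and Csikv\'ari~\cite{BC1}: for $x\ge1$ and $0\le y\le1$, along $d$-regular graphs whose girth tends to infinity, $T(G_j;x,y)^{1/|V(G_j)|}$ converges to
\[
\frac{(d-1)^{d-1}}{((d-1)^2-x)^{d/2-1}}\quad\text{if }x\le d-1,\qquad\text{and to}\qquad\frac{x^{d/2}}{(x-1)^{d/2-1}}\quad\text{if }x\ge d-1.
\]
These are the values of $\theta_d(x,y)$.
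\end{proof}

The same tail estimate proves the third theorem. Recall that Benjamini--Schramm convergence means that, for each $J$, the isomorphism type of the rooted ball of radius $J$ around a uniformly random vertex converges in distribution.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Assume first that $x,y>1$, so that $0<q\le1$. Let $G$ be a member of the sequence, with $n$ vertices. Adding a vertex to $U$ lowers the number of clusters avoiding $U$ by at most one. So $P_G[U]\le P_G[U\cup\{i\}]\le P_G[U]/q$, and~\eqref{eq:Q} gives
\[
0\le\frac1n\log Q(t)-\frac1n\log Q(1)\le\log\Bigl(t+\frac{1-t}{q}\Bigr).
\]
By Lemma~\ref{lem:tail}(2), the number $-\frac1n\log Q(t)$ differs from
\[
\frac1n\sum_{i\in V}\ \sum_{|m|\le J}\frac{m_i}{|m|}\,c_mt^{|m|}
\]
by at most $t^J\log\lambda+O(1/n)$. Here the last term accounts for the monomials containing $z_r$, and its implied constant depends only on $x$, $y$, $J$ and the degree bound. The inner sum is determined by the ball of radius $J$ around $i$, so the displayed average converges along the sequence. Both error bounds can be made arbitrarily small by taking $t$ close to $1$ and then $J$ large. Hence $\frac1n\log Q(1)$ converges. Since $|E|/n$ converges too, Observation~\ref{obs:tutte} gives the claim.

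If $x=1$ or $y=1$, approximate $(x,y)$ by points $(x',y')$ with $x'>x$, $y'>y$ and $(x'-1)(y'-1)\le1$, and use
\[
T(G;x,y)\le T(G;x',y')\le(x'/x)^{n}\,(y'/y)^{|E|}\,T(G;x,y).\qedhere
\]
\end{proof}

Specializing Theorem~\ref{thm:main} gives the bounds announced in the introduction.

\begin{cor}\label{cor:counts}
Let $G$ be a connected $d$-regular graph on $n$ vertices, $d\ge3$, and let $\rho$ be the positive root of $\rho+\rho^2+\dots+\rho^{d-1}=1$. Then
\begin{align*}
\alpha(G)\le F(G)&\le\left(\frac{(d-1)^{d-1}}{(d^2-2d-1)^{d/2-1}}\right)^{n},\\
\alpha^*(G)&\le 2^{dn/2}\,\bigl(1-2^{1-d}\bigr)^{n-1},\\
C(G)&\le\bigl(2-\rho^{d-1}\bigr)^{dn/2}\,\bigl(1-\rho^d\bigr)^{n-1-dn/2}.
\end{align*}
The exponential growth rate is optimal for each of $\alpha$, $F$, $\alpha^*$ and $C$. In particular, Conjecture~\ref{conj:forest} is true.
\end{cor}

\begin{proof}
At $(2,1)$ we have $\kappa=(d^2-2d-1)/(d-1)\ge1$. At $(0,2)$ the solution of~\eqref{eq:rho} is $1/2$, so $\kappa=1-2^{1-d}$ and $\mu=2\kappa$. At $(1,2)$ we have $s=1$, and~\eqref{eq:rho} gives the root in the statement. Optimality follows from Theorem~\ref{thm:main}(2), applied to components of lifts of $K_{d+1}$ of growing girth. The bound for $F$ extends to disconnected graphs because $F$ is multiplicative over components.
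\end{proof}

Finally, Theorem~\ref{thm:main} shows how little room there is in the multiplicative Merino--Welsh conjecture. The matroid counterexamples of~\cite{BCCP} are obtained by doubling every element of a uniform matroid whose rank is two thirds of its size. The corresponding graph $G^{(2)}$ is obtained by doubling every edge of a connected cubic graph $G$ of large girth, with $n$ vertices. The subset expansion gives
\[
T(G^{(2)};x,y)=(1+y)^{n-1}\,T\Bigl(G;\frac{x+y}{1+y},\,y^2\Bigr).
\]
So $\alpha^*(G^{(2)})$ is an evaluation of $T(G)$ at $(2/3,4)$, where $q=-1$ and $\rho=(\sqrt{17}-3)/4$. As the girth tends to infinity,
\[
\left(\frac{\alpha(G^{(2)})\,\alpha^*(G^{(2)})}{\tau(G^{(2)})^2}\right)^{1/n}\longrightarrow\frac{3\,\theta_3(2,0)\,\theta_3(2/3,4)}{4\,\theta_3(1,1)^2}=1.0214\ldots
\]
These graphs therefore satisfy the conjecture, but only by about two per cent per vertex.

\end{document}
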